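# Backward uniqueness for the Ricci flow through conical singularities and neckpinches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Type I Ricci flow is determined by its metric at the singular time for two classes of singularities: conical singularities in all dimensions, under a topological condition, and a class of neckpinches containing those of Angenent and Knopf. As a consequence, the Kähler–Ricci flow on compact surfaces is backward unique through all of its surgeries, with no further hypothesis.

## 1. Introduction

Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed connected manifold $M^n$, $n\ge3$. It is *Type I* if $|\mathrm{Rm}|\le C/(T-t)$. Let $\Omega$ be the open set on which the curvature stays locally bounded, and put $S=M\setminus\Omega$. On $\Omega$ the flow converges smoothly to the *terminal metric* $\hat g$.

Does $\hat g$ determine the flow? If $\Omega$ is empty it does not, since many flows shrink to a round point. The problem concerns local singularities.

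**Previous results.** Kotschwar [K1] proved backward uniqueness for complete flows of bounded curvature, which settles the case $S=\emptyset$. Kotschwar and Wang [KW1, KW2] proved uniqueness theorems for shrinking solitons with conical or cylindrical ends. Kotschwar [K3] proved backward uniqueness for flows with quadratic curvature decay that terminate in an exact cone on a noncompact end, and deduced that they are solitons.

For mean curvature flow, Daniels-Holgate and Hershkovits [DH] conjectured backward uniqueness through the singularities of compact surfaces, and proved it at asymptotically conical singularities. A related linear theorem, on flows emerging from nondegenerate cylindrical singularities, is in [DHS, §6]. I know of no earlier backward uniqueness theorem at a local singularity of a closed Ricci flow.

**Results.** A point $p\in S$ is *conical with model $N$* if all Type I blow-up limits at $p$ are the self-similar flow of one complete, noncompact, nonflat gradient shrinker $N$ with quadratic curvature decay. Such limits are always nonflat shrinkers [EMT], and asymptotically conical tangent flows are unique [LYZ]. Call $N$ *one-ended* if it has one end and the fundamental group of that end surjects onto $\pi_1(N)$.

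**Theorem 1.** *Let $(M,g(t))$ and $(\tilde M,\tilde g(t))$, $0\le t<T$, be closed connected Type I Ricci flows of dimension $n$. Suppose every singular point of $g$ is conical. Let $\varphi:\Omega\to\tilde M$ be smooth, with $\varphi^*\tilde g(t)\to\hat g$ in $C^\infty_{\rm loc}(\Omega)$.*

*(a) If $\tilde M=M$, $\varphi$ is the inclusion and $\Omega$ is dense, then $\tilde g(t)=g(t)$ for all $t$.*

*(b) If all models are one-ended, then $\varphi$ extends to a smooth covering $M\to\tilde M$ with $\varphi^*\tilde g(t)=g(t)$ for all $t$.*

Nothing beyond the Type I bound is assumed about the singularities of $\tilde g$.

Call $\hat g$ *tame* if there is a smooth $\rho:\Omega\to(0,1/3]$, with $\{\rho\ge\epsilon\}$ compact for every $\epsilon>0$, such that, relative to $\hat g$ and with $r=\rho|\log\rho|^{-1/2}$,
$$|\mathrm{Rm}|+|\nabla^2\rho|^2+|\nabla^3\rho|\le Cr^{-2},\tag{1.1}$$
$$|\nabla\rho|\to1\quad\text{and}\quad \rho\nabla^2\rho\ge-o(1)\hat g\qquad\text{as }\rho\to0.\tag{1.2}$$
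This condition involves no symmetry. It allows both cones and the cusps left by neckpinches.

**Theorem 2.** *Let $g,\tilde g$ be Type I Ricci flows on $M\times[0,T)$. Suppose that $n=3$ or that every $g(t)$ is locally conformally flat. If $\Omega$ is dense, $\hat g$ is tame and $\tilde g(t)\to\hat g$ in $C^\infty_{\rm loc}(\Omega)$, then $\tilde g\equiv g$.*

*In particular, each Angenent–Knopf neckpinch [AK2] is the only Type I flow on $S^n$, symmetric or not, with its terminal metric.*

**Corollary 3.** *(a) If two Kähler–Ricci flows on compact connected surfaces have volume-noncollapsed singularities at time $T$, then every isometry of their terminal metrics extends to an isometry of the flows.*

*(b) If two Kähler–Ricci flows on such surfaces, continued by the canonical surgical contractions of [SW], are isometric at one nonsingular time, then they are isometric at all earlier times.*

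Type II singularities are not treated. For neckpinches other than those of [AK2], tameness remains a hypothesis.

**Method.** The key idea comes from [K3]: Carleman estimates for the PDE–ODE system of two flows need no soliton background, only a good radial function on the terminal slice, and analytic continuation along paths reaches the rest of the manifold. On a closed manifold the first step gives smallness instead of equality. We therefore continue *approximate* isometries, and control their monodromy by the second variation of length.

The division into a decay estimate and a conditional uniqueness theorem with weight $\exp(k\tau^{-\beta})$ is taken from [DH], as is the use of the shrinker's Gaussian weight near the singularity. The weight in §5 descends from [ESS].

## 2. Preliminaries

From now on we use the time $\tau=T-t$, so $\partial_\tau g=2\mathrm{Ric}$, and we consider only small $\tau$. The derivative $D_\tau V=\partial_\tau V+\mathrm{Ric}(V)$ extends to tensors and preserves $g$.

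In §§2–6, both flows are Type I, $\hat g$ is tame, and $\varphi$ is as in Theorem 1. On $\Omega$ we write $\tilde g$ for $\varphi^*\tilde g$ and put $h=g-\tilde g$.

We use Perelman's noncollapsing theorem [P] and the local Bando estimates [K2]. The latter say that if $|\mathrm{Rm}|\le Cs^{-2}$ on a parabolic ball of radius $cs$ ending at a point, then at that point
$$|\nabla^m\mathrm{Rm}|\le A^{m+1}m!\,s^{-2-m}\qquad(m\ge0),\tag{2.1}$$
with $A=A(n,c,C)$. Thus (2.1) holds everywhere for both flows with $s=\sqrt\tau$, and their injectivity radii are at least $c\sqrt\tau$.

**Lemma 2.1.** *Both flows satisfy $|\mathrm{Rm}|\le Cr^{-2}$ on $\Omega$ at all times.*

*Proof.* The $\hat g$-ball $B(x,cr(x))$ is precompact in $\Omega$, and $r$ is comparable to $r(x)$ on it. For either flow let $Q(x)=\sup_\tau|\mathrm{Rm}|(x,\tau)$, and suppose $Q(x_i)r(x_i)^2\to\infty$. Choose $y_i$ maximizing $Q(y)(cr(x_i)-d_{\hat g}(x_i,y))^2$ on this ball, and rescale by $Q(y_i)$.

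A subsequence converges smoothly to a complete flow of bounded curvature on $\tau\ge0$ that is flat at $\tau=0$. By [K1] it is always flat. But the Type I bound shows that $Q(y_i)$ is attained at a bounded rescaled time, so the limit is not flat. ∎

Hence (2.1) also holds with $s=r$ on $\mathcal R=\{\tau\le cr^2\}$. Integrating the flow equations there gives
$$|\hat\nabla^m(g-\hat g)|+|\hat\nabla^m(\tilde g-\hat g)|\le C_m\tau r^{-2-m}.\tag{2.2}$$

A quantity is *polynomial* if it is $O(\tau^{-C})$, and *negligible* if it is $O(\exp(-\tau^{-a}))$ for some $a>0$. The constants must be uniform in all points and curves involved. Negligibility survives multiplication by $\exp(C|\log\tau|^C)$. By integrating (2.1), the two metrics, their inverses and their derivatives are polynomial relative to fixed metrics on $M$ and $\tilde M$.

By *interpolation* we mean repeated use of Landau's inequality along geodesics. If $|Z|\le\epsilon\le1$ and $s^j|\nabla^jZ|\le B$ for $j\le m+1$ on a ball of radius $s$, with $B\ge1$, then $s^m|\nabla^mZ|\le C_mB\epsilon^{2^{-m}}$ at its centre. In particular, a negligible tensor with polynomial derivatives on a ball of radius $\tau^C$ has negligible derivatives at the centre.

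## 3. Approximate isometries

A *matching* at $(x,\tau)$ is a linear isometry $P:(T_xM,g(\tau))\to(T_y\tilde M,\tilde g(\tau))$, for some $y\in\tilde M$. Its defects are
$$\Theta_m(P)=\nabla^m\mathrm{Rm}-P^*\tilde\nabla^m\widetilde{\mathrm{Rm}}.$$
The matchings at $(x,\tau)$ form a copy of the orthonormal frame bundle of $\tilde M$. We give it the natural metric induced by $\tau^{-1}\tilde g(\tau)$.

Matchings can be moved in two ways.

* *Time transport* fixes $x,y$ and keeps $P$ parallel for $D_\tau$ and $\tilde D_\tau$.
* *Rolling* along a curve $\gamma$ at a fixed time is Cartan's development: solve $\tilde\gamma'=P\gamma'$ with $P$ parallel. Since $\tilde M$ is closed, this is possible along every curve in $M$, including curves that meet $S$.

For $x\in\Omega$, let $P_x(\tau)$ be the time transport of $d\varphi_x$ from $\tau=0$. Identifying tangent spaces by $d\varphi$, we have
$$\partial_\tau P_x=P_x\,\mathrm{Ric}-\widetilde{\mathrm{Ric}}\,P_x,\qquad P_x(0)=I.\tag{3.1}$$
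Thus $u=|P_x-I|_g$ satisfies
$$\partial_\tau u\le C|\mathrm{Rm}|u+C|\Theta_0(P_x)|(1+u),\tag{3.2}$$
and $|h|\le Cu$ when $u\le1/2$.

Differentiate (3.1) in space and apply (2.1), with $s=r$ up to time $cr^2$ and $s=\sqrt\tau$ afterwards. This shows that all spatial derivatives of $x\mapsto P_x(\tau)$ and of $h$ are polynomial on $\{\rho\ge\tau\}$.

After scaling so that $s=1$ in (2.1), put
$$b_0=\frac1{2A},\qquad E_b(P)=\sum_{m\ge0}\frac{b^m}{m!}|\Theta_m(P)|.$$
Then $E_{b_0}\le4A$.

**Lemma 3.1.** *On $\mathcal R$, $\ |P_x-I|+r^m|\nabla^mh|\le C_m\exp(-c_mr^2/\tau)$.*

*Proof.* We use Ovsyannikov's iteration. Scale so that $r(x)=1$. Commuting one derivative with $D_\tau+\Delta$ on a tensor $Z$ of rank $k$ produces $O(k+1)$ terms $\mathrm{Rm}*\nabla Z$ and $\nabla\mathrm{Rm}*Z$. By Leibniz's rule,
$$D_\tau\nabla^m\mathrm{Rm}=-\operatorname{tr}\nabla^{m+2}\mathrm{Rm}+\sum_{i=0}^mB_{m,i}(\nabla^i\mathrm{Rm},\nabla^{m-i}\mathrm{Rm}),$$
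where the $B_{m,i}$ are universal bilinear maps of norm at most $C(m+1)^2\binom mi$.

Subtract the equations of the two flows using $P_x$, noting that $\Theta_m=0$ at $\tau=0$. For $b_0/2\le b<b'\le b_0$, (2.1) gives
$$E_b(\tau)\le C\int_0^\tau\sum_m(m+1)^2\frac{b^m}{m!}|\Theta_m|\le\frac{C}{(b'-b)^2}\int_0^\tau E_{b'}.$$
Iterating over $k$ equal steps in $b$ yields
$$E_{b_0/2}\le4A(Ck^2\tau)^k/k!\le4A(Cek\tau)^k.$$
Take $k=\lfloor c/\tau\rfloor$ to get $|\Theta_0|\le Ce^{-c/\tau}$. Now apply (3.2) and interpolate, using (2.2). ∎

In the next three lemmas we scale time to $1\le\tau\le2$. Constants depend only on $n$, $A$ and the injectivity radius bound.

**Lemma 3.2 (analytic continuation).** *There is $\theta\in(0,1)$ with the following property. Suppose $|\Theta_0|\le\epsilon\le1$ after every roll of $P$ of length at most $b_0$. Then after every roll of length at most $\ell$,*
$$|\Theta_0|+|\Theta_1|\le C\epsilon^{\theta^{\ell+1}}.$$

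*Proof.* Fix unit vectors $v_1,\dots,v_m$. Roll along the broken geodesic that follows the parallel translate of $v_i$ for signed length $s_i$, for $i=1,\dots,m$. Let $G(s_1,\dots,s_m)$ be a component of the final $\Theta_0$ in a parallel frame.

The covariant derivative of $\Theta_k$ along a roll is $\Theta_{k+1}(\gamma',\cdot)$. Hence
$$G(s)=\sum_\alpha\Theta_{|\alpha|}(P)(v_1^{\alpha_1},\dots,v_m^{\alpha_m},\cdot)\frac{s^\alpha}{\alpha!}.$$
By (2.1), this series is holomorphic and bounded by $4A$ on the complex ball $\sum|s_i|\le b_0$. It is at most $\epsilon$ at real points.

If $\sum|s_i|\le b_0/3$, apply the two-constants theorem to $\zeta\mapsto G(\operatorname{Re}s+\zeta\operatorname{Im}s)$ on the upper half of $|\zeta|\le2$. This gives $|G(s)|\le C\epsilon^{\theta_0}$, with $C$ and $\theta_0>0$ independent of $m$. Cauchy's estimate for $\partial_{s_1}\cdots\partial_{s_m}G(0)$, on the polydisc of radius $b_0/3m$, now gives
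$$|\Theta_m(P)|\le C^{m+1}m!\,\epsilon^{\theta_0}.$$
So $E_b(P)\le C\epsilon^{\theta_0}$ for a small fixed $b$. By Hölder's inequality, $\log E_b$ is convex in $\log b$. Therefore $E_{b_0/2}(P)\le C\epsilon^{\theta_1}$ for some $\theta_1>0$.

Along a unit-speed roll $P(\sigma)$ we have $\frac d{d\sigma}|\Theta_m|\le|\Theta_{m+1}|$, so $E_{b-\sigma}(P(\sigma))$ is nonincreasing. For $\sigma\le b_0/4$ it follows that
$$E_{b_0/2}(P(\sigma))^2\le4A\,E_{b_0/4}(P(\sigma))\le4A\,E_{b_0/2}(P(0)).$$
Iterate $\lceil4\ell/b_0\rceil$ times. ∎

**Lemma 3.3 (monodromy).** *Let all curves below have length at most $\ell$.*

*(a) Rolling along a fixed curve is $e^{C(1+\ell)}$-Lipschitz in $P$. Time transport and $\Theta_0$ are $C$-Lipschitz in $P$.*

*(b) Roll $P$ along curves $\gamma_u$, $0\le u\le u_0$, with common endpoints and $|\partial_u\gamma|\le1$. If $|\Theta_0|\le\epsilon$ throughout, the results for $u=0$ and $u=u_0$ are within $u_0e^{C(1+\ell)}\epsilon$ of each other.*

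*(c) Let $P(\tau)$ be parallel in time, and let $Q(\tau)$ be its roll along a fixed curve at time $\tau$. If $|\Theta_0|+|\Theta_1|\le\epsilon$ throughout, then $Q(\tau)$ is within $e^{C(1+\ell)}\epsilon$ of the time transport of $Q(1)$.*

*Proof.* For a family of rolls put $\xi=P^{-1}\partial_u\tilde\gamma-\partial_u\gamma$ and $\eta=P^{-1}\nabla_uP$. Commuting derivatives gives, along $\gamma$,
$$\xi'=\eta\gamma',\qquad\eta'=(P^*\widetilde{\mathrm{Rm}})(\gamma',\xi)-\Theta_0(\gamma',\partial_u\gamma).$$
Gronwall's inequality proves (b) and the first assertion of (a). The rest of (a) follows from the bounds on $\widetilde{\mathrm{Rm}}$ and $\tilde\nabla\widetilde{\mathrm{Rm}}$.

For (c), put $\xi=P^{-1}\partial_\tau\tilde\gamma$ and $\eta=P^{-1}D_\tau P$, where $D_\tau$ is taken along the moving curve. Commuting $D_\tau$ with differentiation along the curve produces the additional terms $\mathrm{Ric}(\gamma')$ and $\nabla\mathrm{Ric}*\gamma'$, in the same form for both flows. Thus
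$$\xi'=\eta\gamma'+\Theta_0*\gamma',\qquad\eta'=(P^*\widetilde{\mathrm{Rm}})(\gamma',\xi)+\Theta_1*\gamma',$$
with zero initial data. Apply Gronwall's inequality again. ∎

Doubling $\tau$ can multiply the length of a curve by a large factor. The next lemma replaces this factor by an additive constant.

**Lemma 3.4 (shortening).** *Let $\gamma$ have $g(1)$-length $\ell$. There is a homotopy $\gamma_u$, $0\le u\le e^{C(1+\ell)^2}$, with fixed endpoints, from $\gamma$ to a curve of $g(2)$-length at most $\ell+C$. Relative to $g(2)$, its curves have length at most $C(1+\ell)$, and $|\partial_u\gamma|\le1$.*

*Proof.* Parametrize $\gamma$ on $[0,1]$ with constant $g(1)$-speed. Let $\Gamma$ be the set of $H^1$ curves with the same endpoints and $\int|\dot\gamma|^2_{g(2)}\le B^2$, where $B=C(1+\ell)$ with $C$ large. It is compact in the uniform topology.

Call two curves *adjacent* if their uniform distance is less than a small fixed $\iota\le1$, well below the convexity radius. Let $\Gamma_0$ be the set of curves joined to $\gamma$ by a chain of adjacent curves in $\Gamma$. It is open and closed in $\Gamma$.

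The $g(\tau)$-energy attains a minimum $L(\tau)^2$ on $\Gamma_0$. By comparison with $\gamma$, a minimizer has $g(2)$-energy strictly below $B^2$. It is therefore a stable geodesic. As in the Hamilton–Perelman distance estimate [P, Lemma 8.3], test the second variation with parallel fields cut off within unit distance of the endpoints. This gives $\int\mathrm{Ric}(\gamma',\gamma')\,ds\le C$ along the minimizer, in arclength. The Lipschitz function $L$ thus has upper right derivative at most $C$, and $L(2)\le\ell+C$.

Curves in $\Gamma$ are $\frac12$-Hölder with constant $B$. Recording their positions in a fixed fine net at $CB^2$ equally spaced parameter values covers $\Gamma$ by $e^{CB^2}$ sets of diameter less than $\iota$. A shortest chain from $\gamma$ to the $g(2)$-minimizer meets each of these sets at most twice. Join consecutive curves of that chain by geodesic homotopies. ∎

## 4. The Carleman scheme

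Integrals and norms in this section are over spacetime, and $\|Z\|_\Phi=\|e^\Phi Z\|_{L^2}$. For a function $q$ and a vector field $W$ put
$$\mathcal S=\Delta+q,\qquad\mathcal A=D_\tau+\nabla_W+\tfrac12(\operatorname{div}W+R).$$
If $v=e^\Phi Z$, $W=-2\nabla\Phi$ and $q=|\nabla\Phi|^2-\Phi_\tau$, then
$$e^\Phi(D_\tau+\Delta)Z=(\mathcal S+\mathcal A)v-\tfrac12Rv.\tag{4.1}$$

**Lemma 4.1.** *For any $q,W$, any function $\mu$ and any compactly supported tensor $v$,*
$$\|(\mathcal S+\mathcal A)v\|^2\ge\int\Big[(\mu g-2\mathrm{Ric}-2\nabla W)(\nabla v,\nabla v)-\big(q_\tau+Wq+\mu q+\tfrac14\mu^2\big)|v|^2-C\mathcal E|v||\nabla v|\Big],$$
*where $\mathcal E=|\nabla\mu|+|\nabla\operatorname{div}W|+|\nabla\mathrm{Rm}|+|W||\mathrm{Rm}|$.*

*Proof.* Use $\partial_\tau dV=R\,dV$ and $[\nabla_i,D_\tau]v=R_{ij}\nabla_jv+\nabla\mathrm{Ric}*v$. Integration by parts gives
$$2\langle\mathcal Sv,\mathcal Av\rangle=-\int\big[2(\mathrm{Ric}+\nabla W)(\nabla v,\nabla v)+(q_\tau+Wq)|v|^2+O(\mathcal E|v||\nabla v|)\big].$$
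Pairing $\mathcal Sv$ with $\mu v$ gives
$$\int\mu(|\nabla v|^2-q|v|^2)\le\|\mathcal Sv\|^2+\int\big(\tfrac14\mu^2|v|^2+|\nabla\mu||v||\nabla v|\big).$$
Combine these with $\|(\mathcal S+\mathcal A)v\|^2\ge\|\mathcal Sv\|^2+2\langle\mathcal Sv,\mathcal Av\rangle$. ∎

Let $s=r$ or $s=\sqrt\tau$. Consider a region where (2.1) holds, the two metrics are uniformly equivalent, and $s^m|\nabla^mh|\le C$ for $m\le2$. Put
$$X=\nabla\mathrm{Rm}-\tilde\nabla\widetilde{\mathrm{Rm}},\qquad Y=\sum_{m=0}^2s^{m-3}|\nabla^mh|,\qquad U=|X|+s|\nabla X|+Y.$$
Kotschwar's PDE–ODE system [K3, Proposition A.2], with the scale made explicit, reads
$$|(D_\tau+\Delta)X|\le Cs^{-2}(|X|+Y),\qquad\sum_{m=0}^2s^{m-3}|D_\tau\nabla^mh|\le Cs^{-2}U.\tag{4.2}$$
It is obtained by subtracting the evolution equations for $\nabla\mathrm{Rm}$ and differentiating $\partial_\tau h=2(\mathrm{Ric}-\widetilde{\mathrm{Ric}})$ twice. The absence of $\nabla X$ from the right side of the first inequality is what permits arbitrary Type I constants.

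**Lemma 4.2.** *Suppose that on this region $-\Phi_\tau\ge\Lambda s^{-2}$, and that for all compactly supported $Z$,*
$$\Lambda\|s^{-2}Z\|_\Phi+\|s^{-1}\nabla Z\|_\Phi\le C\|(D_\tau+\Delta)Z\|_\Phi.\tag{4.3}$$
*If $\Lambda$ is large in terms of the other constants, then every compactly supported cutoff $\chi$ satisfies*
$$\|\chi s^{-2}U\|_\Phi\le C\big\|(|\chi_\tau|+|\Delta\chi|+s^{-1}|\nabla\chi|)U\big\|_\Phi.\tag{4.4}$$

*Proof.* Integrating $\partial_\tau(s^{2m-8}e^{2\Phi}|Z|^2dV)$ gives $\Lambda\|s^{m-5}Z\|_\Phi\le C\|s^{m-3}D_\tau Z\|_\Phi$. Apply this to $\chi\nabla^mh$, and apply (4.3) to $\chi X$.

Let $I_1,I_2,I_3$ be the weighted norms of $\chi s^{-2}X$, $\chi s^{-1}\nabla X$ and $\chi s^{-2}Y$. Let $J$ be the norm on the right of (4.4). By (4.2),
$$\Lambda I_1+I_2\le C(I_1+I_3+J),\qquad\Lambda I_3\le C(I_1+I_2+I_3+J).$$
For large $\Lambda$ these imply $I_1+I_2+I_3\le CJ$. ∎

## 5. Decay outside the core

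Put $\omega(\tau)=\sqrt\tau\,|\log\tau|^{9/10}$.

**Proposition 5.1.** *For each fixed $c>0$, the tensors $h$ and $P_x-I$ and all their spatial derivatives are negligible on $\{\rho\ge c\,\omega(\tau)\}$.*

*Proof.* **The weight.** Let $\tau_0$ be small, and set
$$L=|\log\tau_0|,\quad\rho_1=\sqrt{\tau_0}\,L^{4/5},\quad y=\rho/\rho_1,\quad K=\tau_0^{-1/8},$$
$$\alpha(\tau)=K(1-\tau/\tau_0),\qquad\Phi=\alpha y^{3/2},\qquad\mu=\Phi/\rho^2.$$
Work on the region $\{\rho_1<\rho<\rho_0,\ \tau>0,\ \alpha>K^{1/8}\}$. There
$$r^2/\tau_0\ge y^2L^{3/5},\qquad\tau_0\rho r^{-3}\le L^{-1/10},\qquad\mu r^2\ge K^{1/8}/L\to\infty.\tag{5.1}$$
In particular, the region lies in $\mathcal R$.

Let $\epsilon=1/100$. Fix $\rho_0$ small and then take $\tau_0$ small. By (1.1), (1.2), (2.2) and (5.1), relative to $g(\tau)$ we have
$$\big||\nabla\rho|^2-1\big|\le\epsilon,\qquad\rho\nabla^2\rho\ge-\epsilon g,\qquad2|\mathrm{Ric}|\le\epsilon\mu,$$
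and (1.1) still holds.

**The Carleman estimate.** Take $W$ and $q$ as in (4.1), so $q=|\nabla\Phi|^2+|\Phi_\tau|\ge\mu^2\rho^2$. We have
$$4\nabla^2\Phi=\mu(6\rho\nabla^2\rho+3\,d\rho^2)\ge\mu(3\,d\rho^2-6\epsilon g).$$
Hence $\mu g-2\mathrm{Ric}-2\nabla W\ge(1-7\epsilon)\mu g$. Since $\Phi_{\tau\tau}=0$,
$$\begin{aligned}-(q_\tau+Wq)&=-4\langle\nabla\Phi,\nabla\Phi_\tau\rangle+(4\nabla^2\Phi+2\mathrm{Ric})(\nabla\Phi,\nabla\Phi)\\&\ge9(1-\epsilon)\mu|\Phi_\tau|+(3-10\epsilon)\mu|\nabla\Phi|^2\ \ge\ 2\mu q.\end{aligned}$$
By (5.1), as $\tau_0\to0$,
$$\mathcal E\le C(\mu\rho r^{-2}+r^{-3})=o(\mu\sqrt q),\qquad\mu^2+R^2=o(\mu q).$$
Lemma 4.1 and (4.1) therefore give
$$\int\mu(|\nabla v|^2+q|v|^2)\le C\|(D_\tau+\Delta)Z\|_\Phi^2.$$
Now $e^\Phi|\nabla Z|\le|\nabla v|+\sqrt q\,|v|$, $\ \mu q\ge(\mu r^2)^3r^{-4}$ and $-\Phi_\tau\ge Kr^{-2}$. So Lemma 4.2 applies with $s=r$.

**The cutoff.** Choose $\chi$ equal to $1$ where $2\rho_1\le\rho\le\rho_0/2$ and $\alpha\ge2K^{1/8}$, with derivatives bounded by powers of $\tau_0^{-1}$. Lemma 3.1 gives $U\le Cr^{-3}e^{-cr^2/\tau}$, so the cutoff at $\tau=0$ can be removed. The derivatives of $\chi$ are then supported in three sets.

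* Where $y\le2$, we have $\Phi\le3K$.
* Where $\alpha\le2K^{1/8}$, we have $\Phi-cr^2/\tau\le2K^{1/8}y^{3/2}-cy^2\le CK^{1/2}$.
* Where $\rho\ge\rho_0/2$, we have $\Phi\le\tau_0^{-7/8}\le cr^2/\tau$.

The right side of (4.4) is thus at most $\tau_0^{-C}e^{3K}$. On $\{4\rho_1\le\rho\le\rho_0/2,\ \tau\le\tau_0/2\}$ we have $\Phi\ge4K$. The $L^2$ norm of $h$ on this set is therefore at most $\tau_0^{-C}e^{-K}$.

Noncollapsing and the bounds on the space and time derivatives of $h$ turn this into $|h|\le Ce^{-cK}$ for $5\rho_1\le\rho\le\rho_0/4$ and $\tau\le\tau_0/2$. Take $\tau_0=2\tau$, so that $\rho_1=o(\omega(\tau))$, and use Lemma 3.1 where $\rho\ge\rho_0/4$. This proves the claim for $h$. Interpolation gives it for the derivatives of $h$. Then (3.1) and a further interpolation give it for $P_x-I$ and its derivatives. ∎

## 6. Decay in the core

**Proposition 6.1.** *The tensors $P_x-I$ and $h$ are negligible, uniformly on all of $\Omega$.*

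*Proof.* Write $P\approx Q$ for matchings at negligible distance. Call a curve *short* at time $\tau$ if its length is $O(\omega(\tau))$. After rescaling, its length is $\ell=O(|\log\tau|^{9/10})$.

By Proposition 5.1, $z\mapsto P_z$ solves the rolling equations up to a negligible error along curves in $\{\rho\ge\omega/4\}$, and $\Theta_0(P_z)$ is negligible there. Lemma 3.3(a) therefore gives:

**(i)** Rolling $P_z$ along a short curve in $\{\rho\ge\omega/4\}$ from $z$ to $z'$ gives a matching $\approx P_{z'}$.

If $\rho(z)\ge\omega/2$, Lemma 3.2 thus applies to $P_z$ with negligible $\epsilon$. Since $\theta^{\ell+1}=\tau^{o(1)}$, we obtain:

**(ii)** If $\rho(z)\ge\omega/2$, rolling $P_z$ along any short curve in $M$ keeps $\Theta_0$ and $\Theta_1$ negligible.

Fix $x\in\Omega$ with $\rho(x)$ small. Define $\tau_0$ by $\omega(\tau_0)=\rho(x)$, and put $\tau_j=2^j\tau_0$ as long as this stays below a fixed small constant. Let $z_j$ be the point with $\rho(z_j)=\omega(\tau_j)$ on the $\hat g$-gradient line of $\rho$ through $x$.

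We construct curves $\gamma_j$ from $z_j$ to $x$, starting with the constant curve $\gamma_0$. Apply Lemma 3.4 to $\gamma_j$ on $[\tau_j,\tau_{j+1}]$ to obtain $\bar\gamma_j$. Let $\gamma_{j+1}$ be the gradient arc from $z_{j+1}$ to $z_j$, followed by $\bar\gamma_j$. The $g(\tau_j)$-lengths $l_j$ of the $\gamma_j$ satisfy
$$l_{j+1}\le l_j+C\sqrt{\tau_j}+2\big(\omega(\tau_{j+1})-\omega(\tau_j)\big).$$
Hence $l_j\le3\omega(\tau_j)$. All these curves, and all curves in the homotopies, are short, uniformly in $x$.

Let $Q_j$ be the roll of $P_{z_j}(\tau_j)$ along $\gamma_j$. Consider four matchings at $(x,\tau_{j+1})$:

1. the time transport of $Q_j$;
2. the roll of $P_{z_j}(\tau_{j+1})$ along $\gamma_j$;
3. its roll along $\bar\gamma_j$;
4. $Q_{j+1}$.

Since $\rho(z_j)\ge\omega(\tau)/2$ on $[\tau_j,\tau_{j+1}]$, (ii) applies throughout that interval. The first two matchings are negligibly close by Lemma 3.3(c). The second and third are negligibly close by Lemmas 3.3(b) and 3.4. The last two are negligibly close by (i) and Lemma 3.3(a).

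Thus $d_j=\operatorname{dist}(Q_j,P_x(\tau_j))$ satisfies $d_0=0$ and $d_{j+1}\le Cd_j+C\exp(-\tau_{j+1}^{-a})$. Therefore
$$d_j\le\sum_{i\ge0}C^{i+1}\exp(-2^{ia}\tau_j^{-a})\le C'\exp(-\tau_j^{-a}).\tag{6.1}$$
By (ii) and Lemma 3.3, $\Theta_0(P_x(\tau))$ is negligible for $\tau\ge\tau_0$, uniformly in $x$. Proposition 5.1 gives the same for $\tau\le\tau_0$, and for points where $\rho$ is not small.

By Lemma 3.1, $u=|P_x-I|$ vanishes to infinite order at $\tau=0$. So (3.2) and the Type I bound give
$$u(\tau)\le C\int_0^\tau(\tau/\sigma)^C\exp(-\sigma^{-a})\,d\sigma,$$
which is negligible. ∎

## 7. Negligible differences vanish

Say that $g$ satisfies **(F)** if, for every $\epsilon>0$, there is a smooth function $F$, defined on $M$ for all small $\tau>0$, with
$$\mathrm{Ric}+\nabla^2F\le\frac{1+\epsilon}{2\tau}\,g,\qquad\tau|F_\tau|+\sum_{m=0}^3\tau^{m/2}|\nabla^mF|\le C_\epsilon.$$

**Proposition 7.1.** *Let $g,\tilde g$ be Type I flows on $M$. If $g$ satisfies (F) and $h=g-\tilde g$ is negligible on $M$, then $h\equiv0$.*

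*Proof.* By interpolation, all derivatives of $h$ are negligible. So (4.2) holds on $M$ with $s=\sqrt\tau$, and $U\le C\exp(-\tau^{-a})$ for some $a\in(0,1)$.

Fix $0<\beta<a$ and take $F$ for $\epsilon=\beta/2$, on an interval $0<\tau\le\tau_*\le1$. Put
$$\Phi=k\tau^{-\beta}-\tfrac12F,\quad W=\nabla F,\quad q=k\beta\tau^{-1-\beta},\quad\mu=(1+\tfrac34\beta)/\tau.$$
Then $e^\Phi(D_\tau+\Delta)Z=(\mathcal S+\mathcal A)v+O(\tau^{-1})v$ and $\mathcal E\le C\tau^{-3/2}$, uniformly in $k$. Moreover,
$$\mu g-2\mathrm{Ric}-2\nabla W\ge\frac\beta{4\tau}g,\qquad-(q_\tau+Wq+\mu q)=\frac{\beta q}{4\tau}.$$
Since $\tau q\ge k\beta$, Lemma 4.1 gives, for large $k$,
$$\int\big(\tau^{-1}|\nabla v|^2+k\tau^{-2}|v|^2\big)\le C\|(D_\tau+\Delta)Z\|_\Phi^2.$$
Also $-\Phi_\tau\ge(k\beta-C)/\tau$. Thus Lemma 4.2 applies with $\Lambda=\sqrt k$.

Take $\chi=\chi(\tau)$ equal to $1$ for $\tau\le\tau_*/2$ and to $0$ near $\tau_*$. The cutoff at $\tau=0$ can be removed because $\beta<a$. We obtain
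$$\|U\|_{L^2(\tau\le\tau_*/4)}\le C\exp\big(k(\tau_*/2)^{-\beta}-k(\tau_*/4)^{-\beta}\big).$$
Letting $k\to\infty$ gives $h=0$ for small $\tau$. By [K1], $h=0$ at all times. ∎

If $\Omega$ is dense, the bound of Proposition 6.1 passes to $M$ by continuity. This proves the following general criterion.

**Theorem 7.2.** *Let $g,\tilde g$ be Type I flows on $M$ that converge smoothly to the same metric on $\Omega$. If $\Omega$ is dense, $\hat g$ is tame and $g$ satisfies (F), then $g\equiv\tilde g$.*

## 8. Neckpinches

*Proof of Theorem 2.* We check (F) with $F=0$. Suppose that $\mathrm{Ric}(x_i,\tau_i)$ has an eigenvalue at least $(1+\epsilon)/2\tau_i$, where $\tau_i\to0$. Rescaling by $\tau_i^{-1}$ gives a complete, noncollapsed Type I ancient limit, defined for all $\tau>0$.

The limit has nonnegative curvature operator, by Hamilton–Ivey pinching or its locally conformally flat extension [Z]. Noncollapsed Type I ancient flows with nonnegative curvature operator are locally symmetric [LR]. So each positive Ricci eigenvalue $\lambda$ satisfies $\partial_\tau(1/\lambda)=2$. As $\lambda$ is finite for all $\tau>0$, we get $\lambda(1)\le1/2$, a contradiction. Theorem 7.2 now applies.

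The flows of [AK2, Theorem 1] are rotationally symmetric, Type I [AK1], and singular only on the equator. On each side, the terminal metric is $ds^2+\psi(s)^2g_{S^{n-1}}$, where near $s=0$
$$\psi\asymp s|\log s|^{-1/2},\qquad0<\psi'\le1,\qquad|\psi\psi''|\le C;$$
see [ACK, §2.1, Table 1]. Since $\nabla^2s=(\psi'/\psi)(\hat g-ds^2)\ge0$, conditions (1.1) and (1.2) hold with $\rho=s$ near the pinch. ∎

## 9. Conical singularities

**Lemma 9.1.** *If every singular point of a Type I flow is conical, then $\hat g$ is tame and (F) holds.*

*Proof.* **The model.** On a model flow $(N,g_N(\tau))$, the normalized potential satisfies
$$\mathrm{Ric}+\nabla^2f=\frac{g_N}{2\tau},\qquad\tau(R+|\nabla f|^2)=f,\qquad\partial_\tau(\tau f)=\tau R.$$
Here $R>0$ and $f$ grows quadratically [CZ], so $|\mathrm{Rm}|\le C/(\tau+\tau f)$. The metric determines $f$. Indeed, two potentials differ by a function with parallel gradient, and a nonflat manifold with decaying curvature cannot split a line.

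As $\tau\downarrow0$, the function $4\tau f$ decreases uniformly to a proper continuous function $\varrho^2$, with $\varrho\ge0$. On $\{\varrho>0\}$ the flow extends smoothly to $\tau=0$. There $|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2g_N(0)$.

**Charts.** Let $p\in S$ have model $N$. We use pseudolocality in the form of [P, Theorem 10.3] and [Lu]: curvature and volume bounds on a ball give curvature bounds on a smaller ball for a definite further time. Applied at a small positive $\tau$, it shows that blow-ups at $p$ converge smoothly *up to $\tau=0$* on compact subsets of $\{\varrho>0\}$. In particular, the limiting base point lies in the compact set $\{\varrho=0\}$.

So, with $\lambda_j=4^{-j}$, there are embeddings $\Psi_j$ of exhausting domains of $N$ into $M$, with $\varrho(\Psi_j^{-1}p)=0$, such that $\lambda_j^{-1}\Psi_j^*g(\lambda_j\tau)\to g_N(\tau)$ in this sense.

The maps $\Psi_j^{-1}\Psi_{j+1}$ subconverge smoothly to isometries $\sigma$ from $g_N(\tau)$ to $4g_N(\tau/4)$. Uniqueness of $f$ gives $\varrho\circ\sigma=\varrho/2$. Hence the connected compact sets $\mathcal K_j=\Psi_j\{\varrho\le1\}$ are strictly nested for large $j$.

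Their intersection $S_p$ is singular because $R>0$ on $N$. The set $\mathcal K_j\setminus S_p$ is covered by the regular annuli $\Psi_i\{1/4<\varrho<2\}$, $i\ge j$. Thus $S_p$ is a relatively open component of $S$, and $S$ has finitely many components.

**Tameness.** On overlapping annuli, the functions $2^{-j}\varrho\circ\Psi_j^{-1}$ agree up to $o(1)$ in every scale-invariant $C^m$ norm. Patch them by a partition of unity, and extend the result away from $S$. The resulting function $\rho$ satisfies
$$|\nabla\rho|\to1,\qquad\rho\nabla^2\rho-(\hat g-d\rho^2)\to0,\qquad|\nabla^3\rho|\le C\rho^{-2}.$$
The charts and the Type I bound give $|\mathrm{Rm}|\le C\rho^{-2}$ at all times. So $\hat g$ is tame.

**Condition (F).** Choose $L$ so that $|\mathrm{Ric}|\le1/2\tau$ on $\{f\ge L\}\subset N$. Choose a smooth concave $\vartheta$ with $\vartheta'=1$ on $(-\infty,L]$ and $\vartheta=0$ on $[2L,\infty)$. Then
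$$\mathrm{Ric}+\nabla^2\vartheta(f)=(1-\vartheta')\mathrm{Ric}+\vartheta'\frac{g_N}{2\tau}+\vartheta''df^2\le\frac{g_N}{2\tau}.$$
For $\tau\in[\lambda_j/4,4\lambda_j]$, transplant $\vartheta(f)$ by $\Psi_j$ near each component of $S$, and extend it by zero. The inequality persists up to $o(1/\tau)$ on $S\cup\{\rho\le C_1\sqrt\tau\}$. For large $C_1$ it holds elsewhere because $|\mathrm{Ric}|\le C\rho^{-2}$. The inequality is preserved by convex combinations, so a partition of unity in $\log\tau$ produces $F$. ∎

Lemma 9.1 and Theorem 7.2 prove Theorem 1(a).

*Proof of Theorem 1(b).* Near a component $S_p$, define the collar and the core by
$$\mathcal C(\tau)=\{\sqrt\tau/4\le\rho\le4\sqrt\tau\},\qquad\mathcal K(\tau)=S_p\cup\{\rho\le4\sqrt\tau\}.$$
By Proposition 6.1 and interpolation, $h$ and $P_x-I$ are negligible with all derivatives on $\{\rho\ge\sqrt\tau/8\}$. Thus, for curves of length $O(\sqrt\tau)$, statement (i) of §6 holds in this set. Statement (ii) holds for $z\in\mathcal C(\tau)$, after increasing $A$ to make $b_0$ small.

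**Extending the matchings.** For $x\in\mathcal K(\tau)$, let $Q_x(\tau)$ be the roll of some $P_z(\tau)$, $z\in\mathcal C(\tau)$, along a curve from $z$ to $x$ of length $O(\sqrt\tau)$.

Up to a negligible error, this does not depend on the choices. Indeed, two choices concatenate to a curve with endpoints in the collar. Since $N$ is one-ended, this curve is homotopic, with fixed endpoints, to a curve in the collar. By Arzelà–Ascoli on $N$, the homotopy can be taken of bounded size in the charts $\Psi_j$. Now apply (i), (ii) and Lemma 3.3.

By Lemma 3.3(c), time transport carries $Q_x(\tau)$ negligibly close to $Q_x(\tau')$ for $\tau'\in[\tau,2\tau]$. Sum these errors as in (6.1). For $x\in S_p$, the transports of $Q_x(2^{-j})$ to a fixed time then converge. Their limit is a time-parallel family $P_x(\tau)\approx Q_x(\tau)$. Define $\varphi(x)$ to be its base point in $\tilde M$. For $x\in\Omega\cap\mathcal K(\tau)$, the same summation, started when $x$ lies in the collar, also gives $P_x(\tau)\approx Q_x(\tau)$.

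**Smoothness.** Consequently, for every $x\in M$, rolling $P_x(\tau)$ along a geodesic of length at most $c\sqrt\tau$ to a point $x'$ gives a matching $\approx P_{x'}(\tau)$. Hence, on $B_{g(\tau)}(x,c\sqrt\tau)$, the map $\varphi$ is negligibly close to
$$\psi_{x,\tau}=\widetilde\exp_{\varphi(x)}\circ P_x(\tau)\circ\exp_x^{-1}.$$

Embed $\tilde M$ in a Euclidean space, and patch these maps at $\tau=2^{-j}$ by a partition of unity at scale $\sqrt\tau$. This gives smooth Euclidean-valued maps $\varphi_j$ that are negligibly close to $\varphi$ and have polynomial $C^m$ norms in a fixed metric on $M$. By interpolation, $\sum_j\|\varphi_{j+1}-\varphi_j\|_{C^m}<\infty$ for every $m$. So $\varphi$ is smooth.

Interpolating $\varphi-\psi_{x,\tau}$ now shows that $d\varphi_x-P_x(\tau)$ is negligible. Therefore $\varphi$ is a local diffeomorphism, hence a covering, and $g-\varphi^*\tilde g$ is negligible on $M$. Proposition 7.1 completes the proof. ∎

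*Proof of Corollary 3.* A volume-noncollapsed finite-time singularity on a compact Kähler surface is Type I [CHM, Theorem A]. All its singularity models are the Feldman–Ilmanen–Knopf shrinker on $\mathcal O_{\mathbb P^1}(-1)$ [CCD, Theorem B]. This shrinker is simply connected and has one end, asymptotic to a nonflat cone [FIK]. Applying Theorem 1(b) to the terminal isometry and to its inverse proves (a).

For (b), suppose the flows are isometric at time $t_1$. If neither has an earlier surgery, apply [K1]. Otherwise let $T<t_1$ be the last surgery time of either flow. By [K1], the same map is an isometry on $(T,t_1]$.

As $t\downarrow T$, each flow converges smoothly to its terminal metric away from the finitely many blown-down points [SW]. The terminal curvature is unbounded exactly at those points, because the cone is nonflat. The isometry therefore matches the two finite sets and restricts to an isometry of terminal metrics. Apply (a), and repeat for the finitely many earlier surgeries. ∎
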